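# The number of permutations sortable by a deque or by two parallel stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic number of permutations sortable by a double-ended queue, and by two stacks in parallel. The growth rate and the polynomial corrections come from one explicit equation. We also prove that neither generating function is D-finite, and we prove two conjectures of Albert and Bousquet-Mélou on corner-weighted quarter plane loops. The first step is a weighted analogue of Bernardi's passage from a shuffle of two parenthesis systems to a pair of trees.

## 1. Introduction

Let $d_n$ and $p_n$ count the permutations of length $n$ sortable by a deque and by two stacks in parallel, respectively. Let $D(t)$ and $P(t)$ be their generating functions. These counting problems go back to Knuth [10] and Pratt [11].

A sequence of operations on two parallel stacks is a shuffle of two parenthesis systems. Equivalently, it is a quarter plane loop with steps N, S, E, W. Let
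$$Q(a,u)=\sum_n Q_n(a)u^n=1+2u+(8+2a)u^2+\cdots$$
count these loops by half-length, with weight $a$ for each factor NW or ES. For $a\ge-1$ put
$$\gamma=\sqrt{2+2a},\qquad \rho(a)=\begin{cases}(2+\gamma)^{-2},& a\ge-\frac12,\\[2pt] \dfrac{-a}{2(a-1)^2},&-1\le a\le-\frac12.\end{cases}$$

### Previous results

* Albert, Atkinson and Linton [1] placed the growth rate of $d_n$ in $(7.890,8.352)$ and that of $p_n$ in $(7.535,8.3461)$.
* Albert and Bousquet-Mélou [2] characterised $P$ by functional equations involving $Q$. Their asymptotic analysis is conditional. They conjectured that $Q$ has nonnegative coefficients in $a+1$ and $u$ (Conjecture 10), that $Q(a,\cdot)$ has radius $\rho(a)$ (Conjecture 11), and that $\partial_uQ$ converges at the radius for $a\ge-1/3$ (Conjecture 12).
* Elvey Price and Guttmann [7] expressed $D$ in terms of $P$. From numerical work they conjectured $d_n\sim c\mu^nn^{-3/2}$ and $p_n\sim c'\mu^nn^{-2.473\ldots}$, with $\mu\approx8.2814$. They asked whether $P$ is D-finite. They also recorded a conjecture of Raschel for the singular exponent of $Q(a,\cdot)$, and observed an exceptional exponent $3/4$ at $a=-1/2$.
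* Elvey Price [6] proved that the two growth rates are equal.

### New results

For $1<\gamma<2$ define $\theta(\gamma)=\arccos(1-2/\gamma)$ and
$$E(\gamma)=1-\frac2{\gamma^2}+\frac{8(\gamma-1)^{3/2}}{2-\gamma}\,I(\theta(\gamma)),\qquad I(\theta)=\int_0^\infty\frac{v^2\tanh(\theta v/2)}{\sinh\pi v}\,dv.$$

**Theorem 1.** *The function $E$ has a unique zero $\gamma_*$. Put $\mu=4/(2-\gamma_*)^2$ and $\alpha_*=\pi/\theta(\gamma_*)$. There are constants $c_D,c_P>0$ such that*
$$d_n\sim c_D\,\mu^n n^{-3/2},\qquad p_n\sim c_P\,\mu^n n^{-1-\alpha_*}.$$

Numerically $\gamma_*\approx1.305$, $\mu\approx8.281$ and $\alpha_*\approx1.473$, in agreement with [7]. The proofs do not use these values.

**Theorem 2.** *Neither $D$ nor $P$ is D-finite. That is, neither satisfies a nontrivial linear differential equation with polynomial coefficients.*

**Theorem 3.** *For every $a\ge-1$ there is $c(a)>0$ such that $Q_n(a)\sim c(a)\rho(a)^{-n}n^{-1-\alpha(a)}$, where*
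$$\alpha(a)=\begin{cases}\pi/\arccos(1-2/\gamma),&a>-\frac12,\\ 3/4,&a=-\frac12,\\ \pi/\arccos(1+1/a),&-1\le a<-\frac12.\end{cases}$$

Since $\alpha(a)>1$ for $a\ne-1/2$, Theorem 3 proves Conjectures 11 and 12 of [2]. It also gives Raschel's exponent and the exceptional value $3/4$. We neither prove nor use Conjecture 10.

### Method

Bernardi [3], giving a map interpretation of a construction of Cori, Dulucq and Viennot [4], explained the formula $Q_n(1)=\mathrm{Cat}_n\mathrm{Cat}_{n+1}$ by turning a shuffle into two independent trees. A shuffle tours two trees *in turns*. The idea we borrow is to trade it for two trees toured *simultaneously*.

Section 2 does this with corner weights, as an identity of generating functions rather than a bijection. The two trees now interact, but through a self-adjoint transfer operator. This controls $Q$ for negative $a$. Sorting needs $a\approx-0.148$, where probabilistic results on walks in cones [5] do not apply directly.

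Section 3 solves the model for $a>1$ by elliptic uniformisation of the kernel, in the tradition of [8], and uses Section 2 to carry the solution to all $a\ge-1$. Sections 4–6 prove the theorems.

### Results we quote

Write $\bar x=1/x$, $\bar y=1/y$, $X=x+\bar x$ and $Y=y+\bar y$.

**(A)** [2, Section 3]. Let $\mathcal Q(x,y)$ count corner-weighted quarter plane walks from the origin by endpoint, with weight $\tau$ per step. Thus $Q(a,\tau^2)=\mathcal Q(0,0)$. Then
$$K\mathcal Q(x,y)=1-\tau\bar y\,(1+(a-1)\tau x)\,\mathcal Q(x,0)-\tau\bar x\,(1+(a-1)\tau y)\,\mathcal Q(0,y),$$
where $K=1-\tau(X+Y)-(a-1)\tau^2(x\bar y+\bar xy)$.

**(B)** [2, Section 3]. The series $s(t)=1-1/P(t)=t+t^2+\cdots$ has nonnegative coefficients, and
$$Q\Big(-s,\frac t{(1+s)^2}\Big)=\frac{1+s}{1-s},\qquad P=1+C(s,tP^2).$$
Here $C(b,v)=v+bv^2+\cdots$ has nonnegative coefficients and is divisible by $v$.

**(C)** [7, equation (2), rewritten using $s$]. We have
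$$2D=2+t+2t(1-t)P-tP\sqrt\Delta,\qquad \Delta=(1+s+2t)^2-16t.$$

**(D)** Transfer [9, Chapter VI]. For $\alpha>0$ put $\varphi_\alpha(w)=-w^\alpha/\sin\pi\alpha$ if $\alpha\notin\mathbb Z$, and $\varphi_\alpha(w)=(-1)^\alpha\pi^{-1}w^\alpha\log(1/w)$ otherwise. Suppose $f$ is analytic at every point of $\{|u|\le1\}\setminus\{1\}$, and for small $1-u$ with $|\arg(1-u)|<3\pi/4$. Suppose that in this sector
$$f=\text{polynomial}+c\,\varphi_\alpha(1-u)+O(|1-u|^{\alpha+\varepsilon}),\qquad c\neq0,\ \varepsilon>0.$$
Then $[u^n]f\sim c\,\pi^{-1}\Gamma(1+\alpha)\,n^{-1-\alpha}$.

**(E)** Elliptic functions [12]. The complete integral $\mathbf K(\lambda)=\int_0^{\pi/2}(1-\lambda\sin^2\phi)^{-1/2}d\phi$ and the nome $\mathbf q(\lambda)=e^{-\pi\mathbf K(1-\lambda)/\mathbf K(\lambda)}=\lambda/16+\cdots$ extend analytically to $\mathbb C\setminus[1,\infty)$. They satisfy
$$\mathbf q\Big(\frac\lambda{\lambda-1}\Big)=-\mathbf q(\lambda),\qquad \mathbf q(1-k^2)^2=\mathbf q\Big(\frac{(1-k)^2}{(1+k)^2}\Big).$$
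For modulus $0<k<1$ write $\mathbf K=\mathbf K(k^2)$, $\mathbf K'=\mathbf K(1-k^2)$ and $q=\mathbf q(k^2)$. Then $|\operatorname{sn}z|\le k^{-1/2}$ for $|\operatorname{Im}z|\le\mathbf K'/2$, with equality on the boundary. For real $z$,
$$k^2\operatorname{sn}^2z=\text{const}-\frac{2\pi^2}{\mathbf K^2}\sum_{j\ge1}\frac{jq^j}{1-q^{2j}}\cos\frac{\pi jz}{\mathbf K}.$$

## 2. From a shuffle to a pair of trees

Let $\mathcal H$ be the space of power series in $x,y$ with square-summable coefficients, viewed inside $L^2$ of the torus $|x|=|y|=1$. Let $\langle\cdot,\cdot\rangle$ be the bilinear pairing that sums products of corresponding coefficients. For a bounded function $\phi$ on the torus, let $T_\phi$ be multiplication by $\phi$ followed by projection onto $\mathcal H$.

If $\phi$ is real, then $T_\phi$ is self-adjoint with spectrum in $[\min\phi,\max\phi]$. Equation (A) gives $T_K\mathcal Q=1$, so for small $\tau$
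$$Q(a,\tau^2)=\langle T_K^{-1}1,1\rangle.\tag{1}$$

Define
$$S=4+\gamma(X+Y)+xy+\bar x\bar y+a(x\bar y+\bar xy).$$
For $a=1$ this is $(2+X)(2+Y)$. Each factor generates the tour of a plane tree, read two steps at a time, so $T_S$ tours two independent trees simultaneously. For other values of $a$, only the weights of the joint steps change.

**Proposition 4 (unshuffling).** *Let $a\ge-1$. For small $\tau$, let $\zeta$ be the small root of $\zeta+1/\zeta=\gamma+1/\tau$. Then*
$$Q(a,\tau^2)=\big\langle(1-\tau^2T_S)^{-1}\Omega,\Omega\big\rangle,\qquad\Omega=\frac{(1-\zeta^2)^2}{(1+\zeta x)(1+\zeta y)}.$$

*Proof.* Take $\tau$ real. Put
$$M(x)=\frac{x+\zeta}{1+\zeta x},\qquad G=\frac{1-\zeta^2}{(1+\zeta x)(1+\zeta y)},\qquad \ell=\frac{1+\zeta}{1-\zeta}.$$
We first show that on the torus
$$K(M(x),M(y))=|G|^2\,(1-\tau^2S(x,y)).\tag{2}$$

Both $\phi=K$ and $\phi=1-\tau^2S$ satisfy
$$\phi=\frac1{16}\sum_{\epsilon,\epsilon'=\pm1}\phi(\epsilon,\epsilon')(2+\epsilon X)(2+\epsilon'Y)+\frac{(a-1)\tau^2}2(x-\bar x)(y-\bar y).$$
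Substitute $M(x)$ for $x$ and multiply by $|1+\zeta x|^2/(1-\zeta^2)$. This operation multiplies $2+X$ by $\ell$, multiplies $2-X$ by $1/\ell$, and fixes $x-\bar x$. So it suffices to compare the four values $\phi(\epsilon,\epsilon')$. We have
$$\ell^2=\frac{1+(2+\gamma)\tau}{1-(2-\gamma)\tau},\qquad K(\epsilon,\epsilon)=\big(1-\epsilon(2+\gamma)\tau\big)\big(1-\epsilon(2-\gamma)\tau\big).$$
Hence $\ell^{2\epsilon}K(\epsilon,\epsilon)=1-(2+\epsilon\gamma)^2\tau^2=1-\tau^2S(\epsilon,\epsilon)$. Also $K(\epsilon,-\epsilon)=1+2(a-1)\tau^2=1-\tau^2S(\epsilon,-\epsilon)$. This proves (2).

The map $Uf=G\cdot f(M(x),M(y))$ is unitary on $L^2$, because $|G|^2$ is the Jacobian of the substitution. It maps $\mathcal H$ onto itself, since its inverse has the same form with $-\zeta$ in place of $\zeta$. Thus (2) gives
$$UT_KU^{-1}=T_G^*(1-\tau^2T_S)T_G.$$
Now $U1=G$, and $G$ is an eigenvector of $T_{\bar x}$ and $T_{\bar y}$ with eigenvalue $-\zeta$. So $T_G^*G=G/(1-\zeta^2)$, that is, $(T_G^*)^{-1}G=\Omega$. Substituting into (1) finishes the proof. ∎

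Let $\mathcal R=\{(a,u):a\ge-1,\ 0<u<\rho(a)\}$.

**Corollary 5.** *For each $a\ge-1$ there is $\rho'>\rho(a)$ such that $Q(a,\cdot)$ is analytic in $\{|u|<\rho'\}\setminus[\rho(a),\rho')$. Moreover $Q$ is continuous on $\mathcal R$ and real-analytic in its interior.*

*Proof.* With $x=e^{i(\phi+\psi)}$ and $y=e^{i(\phi-\psi)}$,
$$S=(2\cos\phi+\gamma\cos\psi)^2+2(1-a)\sin^2\psi.$$
Therefore
$$\max S=\max_{0\le c\le1}\,(6-2a+4\gamma c+4ac^2)=1/\rho(a).$$
The maximum is at $c=1$ if $a\ge-1/2$, and at $c=-\gamma/(2a)$ otherwise. Also $\min S>-1/\rho(a)$, because $S\ge0$ for $a\le1$ and $S\ge8-S(1,1)$ for $a>1$.

The root $\zeta$ is analytic with $|\zeta|<1$ unless $\gamma+1/\tau\in[-2,2]$. That exception forces $\tau$ to be real with $\tau^2\ge(2+\gamma)^{-2}\ge\rho(a)$. So the right side of Proposition 4 provides the continuation, and it remains even in $\tau$. It also has the stated regularity in $(a,u)$. ∎

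## 3. An explicit formula for $Q$

Put
$$m=a+2(a-1)^2u,\qquad B=\frac{(1+2(a-1)u)^2}{4u},\qquad R=B-1-m.$$
Direct expansion gives
$$R^2-4m=B(B-\gamma^2),\qquad B-\gamma^2=\frac{(1-(2+\gamma)^2u)(1-(2-\gamma)^2u)}{4u}.\tag{3}$$
So $B>0$ and $R^2>4m$ on $\mathcal R$. At $u=\rho(a)$,
$$(m,R)=\begin{cases}\big((\gamma-1)^2,\ 2(\gamma-1)\big),&a\ge-\frac12,\\ \big(0,\ -1-\frac1{2a}\big),&a\le-\frac12.\end{cases}\tag{4}$$

If $m\ge0$ at a point of $\mathcal R$, then $a>-1/2$. Since $m$ is nondecreasing in $u$, the function $R$ cannot vanish between that point and $u=\rho(a)$. Hence $R>0$ at that point. It follows that
$$\kappa=\frac2{R+\sqrt{R^2-4m}}$$
is positive throughout $\mathcal R$, and that $m\kappa^2<1$. Let
$$p(v)=v(1+Rv+mv^2)=v(1+v/\kappa)(1+m\kappa v).$$
Put $v_*=\infty$ if $m\ge0$, and $v_*=-1/(m\kappa)$ if $m<0$. Since $p(1)=B>0$, we have $v_*>1$. Define
$$\omega_1=\int_{-\kappa}^0\frac{dv}{\sqrt{-p}},\qquad\omega_2=\int_0^{v_*}\frac{dv}{\sqrt p},\qquad\omega_3=\int_1^{v_*}\frac{dv}{\sqrt p},$$
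$$q=\operatorname{sgn}(m)\,e^{-\pi\omega_2/\omega_1},\qquad\nu=\operatorname{sgn}(m)\,e^{-\pi\omega_3/\omega_1},$$
with $q=\nu=0$ if $m=0$. Thus $|q|,|\nu|<1$.

Reduction to Legendre form gives $\omega_2/\omega_1=\mathbf K(1-\lambda)/\mathbf K(\lambda)$. Here $\lambda=m\kappa^2$ if $m>0$, and $\lambda=\kappa/(\kappa+v_*)=m\kappa^2/(m\kappa^2-1)$ if $m<0$. By (E), in all cases
$$\omega_1=2\sqrt\kappa\,\mathbf K(m\kappa^2),\qquad q=\mathbf q(m\kappa^2),\qquad\nu=q\exp\Big(\frac\pi{\omega_1}\int_0^1\frac{dv}{\sqrt p}\Big).\tag{5}$$

**Proposition 6.** *On $\mathcal R$,*
$$Q(a,u)=1-a+\frac1{\sqrt u}\Big(\frac{2\pi}{\omega_1}\Big)^3\sum_{j\ge1}\frac{j^2q^j}{1-q^{2j}}\cdot\frac{1-\nu^j}{1+\nu^j}.\tag{6}$$

*Proof.* By Corollary 5 and (5), both sides are continuous on $\mathcal R$ and real-analytic in its connected interior. So we may assume $a>1$ and $\tau=\sqrt u<1/(4a)$. Then $m>1$, and $\mathcal Q(x,y)$ is analytic in a neighbourhood of $|x|,|y|\le1$.

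*The boundary equation.* Define
$$H(x)=\tau x\,(1+(a-1)\tau x)\,\mathcal Q(x,0)+(a-1)\tau x.$$
Then $H'(0)=\tau(Q+a-1)$. Reflection in the diagonal exchanges NW and ES, so $\mathcal Q(0,y)=\mathcal Q(y,0)$. Hence, at zeros of the polynomial $xyK$ with $|x|,|y|\le1$, equation (A) gives
$$H(x)+H(y)=xy+(a-1)\tau(x+y).\tag{7}$$

*Parametrising the zeros.* Put $\sigma=m^{-1/2}<1$ and use the modulus $k=\kappa/\sigma\in(0,1)$. Choose $\delta=i\eta$, with $0<\eta<\mathbf K'/2$, such that $k\operatorname{sn}^2\delta=-\sigma$. The substitution $y^2=1/(m\kappa v)$ gives
$$\eta=\int_0^{\sqrt{\sigma/k}}\frac{dy}{\sqrt{(1+y^2)(1+k^2y^2)}}=\frac{\omega_3}{2\sqrt\kappa}.$$
Thus $\nu=e^{-\pi\eta/\mathbf K}$. Set
$$x(z)=k\operatorname{sn}z\operatorname{sn}(z-\delta),\qquad y(z)=x(-z),\qquad V=k\operatorname{sn}^2z,\qquad Z=\operatorname{cn}\delta\operatorname{dn}\delta.$$
The addition formula for sn gives
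$$x+y=\frac{2ZV}{1+\sigma V},\qquad xy=\frac{V(V+\sigma)}{1+\sigma V}.$$

We have $Z>0$ and $Z^2=(1+\sigma/k)(1+\sigma k)=B/m$. Write $\beta=(a-1)u$. Since $m-1=(a-1)(1+2\beta)$, we obtain
$$2\tau Z=\sigma(1+2\beta),\qquad4\beta Z^2=(1+2\beta)(1-\sigma^2),\qquad2(a-1)\tau Z=\sigma^{-1}-\sigma.$$
The first two identities show that
$$xyK=(1+2\beta)xy-\tau(x+y)(1+xy)-\beta(x+y)^2$$
vanishes at $(x(z),y(z))$. The third shows that the right side of (7) equals $V/\sigma=k^2\operatorname{sn}^2z/\kappa$.

*Solving.* The strip $\eta-\mathbf K'/2<\operatorname{Im}z<\mathbf K'/2$ contains the real axis, and $|x(z)|\le1$ in it by (E). In this strip $f(z)=H(x(z))$ is analytic, has period $2\mathbf K$, and satisfies $f(\delta-z)=f(z)$. So
$$f(z)=\sum_{j\ge0}f_j\cos\frac{\pi j(z-\delta/2)}{\mathbf K}.$$
For real $z$, equation (7) reads $f(z)+f(-z)=k^2\operatorname{sn}^2z/\kappa$. Comparing Fourier coefficients with (E) gives
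$$f_j\cos\frac{\pi j\delta}{2\mathbf K}=-\frac{\pi^2}{\kappa\mathbf K^2}\,\frac{jq^j}{1-q^{2j}}\qquad(j\ge1).$$
Since $\tan(\pi j\delta/2\mathbf K)=i(1-\nu^j)/(1+\nu^j)$, it follows that
$$f'(0)=-\frac{i\pi^3}{\kappa\mathbf K^3}\sum_{j\ge1}\frac{j^2q^j}{1-q^{2j}}\cdot\frac{1-\nu^j}{1+\nu^j}.$$
On the other hand, $f'(0)=H'(0)x'(0)=-i\sqrt\kappa\,\tau(Q+a-1)$. Equating the two expressions gives (6). ∎

## 4. Singularities of $Q$

### A summation lemma

Let $g_\theta(v)=v^2\tanh(\theta v/2)/\sinh\pi v$. For $0<\theta<\pi$ and $h>0$ define
$$\Sigma(\theta,w)=h\sum_{j\in\mathbb Z}g_\theta(jh),\qquad w=e^{-2\pi/h}.$$

**Lemma 7.** *Fix $\theta_0\in(0,\pi)$, and put $\alpha=\pi/\theta_0$ and $\vartheta=\pi/\theta-\alpha$. Then $\Sigma$ extends analytically to complex $\theta$ near $\theta_0$ and small $w$ with $|\arg w|<\pi$. In this region:*

*(a) For some $\varepsilon>0$,*
$$\Sigma=A(\theta,w)+8\alpha^3\varphi_\alpha(w)+O\big((|w|+|\theta-\theta_0|)^{\alpha+\varepsilon}\big),$$
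*where $A$ is analytic at $(\theta_0,0)$ and $A(\theta,0)=2I(\theta)$.*

*(b) If $1<\alpha<2$, then for every $M$*
$$\Sigma=A_0(\theta)+A_1(\theta)w+A_2(\theta)w^\alpha e^{\vartheta\log w}+\sum w^\beta(\log w)^d\,\Phi(\vartheta,\vartheta\log w)+O(|w|^M).$$
*The $A_i$ are analytic and $A_2(\theta_0)\ne0$. The sum is finite. In each term $\Phi$ is analytic at the origin, $\beta\in\mathbb N+\alpha\mathbb N$, and either $d=0$ and $\beta\ge2$, or $d=1$ and $\beta\ge3\alpha$.*

*Proof.* In the upper half-plane, the poles of $g_\theta$ lie among the points $in$ with $n\ge1$ an integer, and $ij\pi/\theta$ with $j$ odd. Let $\Gamma_c=\{y+i(c+|y|):y\in\mathbb R\}$.

Poisson summation gives $\Sigma=\sum_{l\in\mathbb Z}\int_{\mathbb R}g_\theta(v)w^{-ilv}dv$. Use evenness, move the contour for $l\ge1$, and sum the geometric series:
$$\Sigma=2I(\theta)+2\int_{\Gamma_{1/2}}\frac{g_\theta(v)}{w^{iv}-1}\,dv.\tag{8}$$
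If $|w|<e^{-\pi}$ and $|\arg w|<\pi$, then $|w^{-iv}|\le|w|^c$ on $\Gamma_c$. If $c$ is neither an integer nor an odd multiple of $\alpha$, then $g_\theta$ and $\partial_\theta g_\theta$ decay exponentially on $\Gamma_c$, uniformly for $\theta$ near $\theta_0$. So (8) gives the continuation, and the same integral over such a $\Gamma_c$ is $O(|w|^c)$.

(a) Take $\varepsilon<1/2$ small and move the contour to $\Gamma_{\alpha-\varepsilon}$. Each pole $in$ crossed contributes an analytic function of $\theta$ times $w^n/(1-w^n)$. In the remaining integral replace $\theta$ by $\theta_0$, at a cost $O(|\theta-\theta_0||w|^{\alpha-\varepsilon})$. Then move to $\Gamma_{\alpha+\varepsilon}$. Up to $O(|w|^{\alpha+\varepsilon})$, the pole at $i\alpha$ contributes
$$4\pi i\operatorname*{Res}_{v=i\alpha}\ g_{\theta_0}(v)w^{-iv}.$$
This equals $8\alpha^3\varphi_\alpha(w)$ if $\alpha\notin\mathbb Z$. If $\alpha\in\mathbb Z$, the pole is double and there is an additional multiple of $w^\alpha$, which we put into $A$.

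(b) Move the contour above height $M$ and expand $1/(w^{iv}-1)=\sum_{l\ge1}w^{-ilv}$. Only finitely many $l$ matter. A pole $in$ that stays separate from the others at $\theta_0$ contributes analytic multiples of $w^{ln}$. A separate pole $ij(\alpha+\vartheta)$ contributes analytic multiples of $w^{lj\alpha}e^{lj\vartheta\log w}$.

Two poles merge at $\theta_0$ only when $j\alpha=n$, and then $j\ge3$. Their joint contribution for a given $l$ is
$$w^{ln}\,\frac{b(\vartheta)e^{lj\vartheta\log w}+\tilde b(\vartheta)}{\vartheta},$$
with $b,\tilde b$ analytic. It is an integral over a fixed circle, so it stays bounded as $\vartheta\to0$. Hence $b(0)+\tilde b(0)=0$. Splitting the numerator as $b\,(e^{lj\vartheta\log w}-1)+(b+\tilde b)$ gives one term with $d=1$ and one with $d=0$. ∎

### Proof of Theorem 3

When $m\ne0$ put
$$h=\frac{\omega_2}{\omega_1},\qquad\theta=\frac{\pi\omega_3}{\omega_2},\qquad N=\frac{2\pi^3}{\sqrt u\,\omega_2^3}.$$
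Then $|q|=e^{-\pi h}$ and $|\nu|=e^{-\theta h}$.

**Case $a>-1/2$.** Near the curve $u=\rho(a)$ we have $m>0$, and (6) becomes
$$Q=1-a+N\,\Sigma(\theta,w),\qquad w=e^{-2\pi/h}.\tag{9}$$
By (4), $p(v)=v(1+(\gamma-1)v)^2$ on the curve. This has no positive root, so $\omega_2$, $\omega_3$, $\theta$ and $N$ extend analytically in $(a,u)$ across the curve. On the curve,
$$\omega_2=\frac\pi{\sqrt{\gamma-1}},\qquad \theta=2\operatorname{arccot}\sqrt{\gamma-1}=\arccos\Big(1-\frac2\gamma\Big),\qquad N=2(2+\gamma)(\gamma-1)^{3/2}.\tag{10}$$

With $k=\kappa\sqrt m$ we have $k+1/k=R/\sqrt m$. So (E) and (3) give
$$w=\mathbf q\Big(\frac{R-2\sqrt m}{R+2\sqrt m}\Big)=\Big(1-\frac u{\rho(a)}\Big)\times(\text{positive analytic function of }a,u).\tag{11}$$
For fixed $a$, the result follows from Lemma 7(a), Corollary 5 and (D).

**Case $-1\le a<-1/2$.** At $u=\rho(a)$, the function $m$ has a simple zero and $R\in[-\frac12,0)$. So $v_*=2/(\sqrt{R^2-4m}-R)$ is analytic there, with value $-1/R$. The substitution $v=v_*\sin^2\phi$ gives
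$$\frac{dv}{\sqrt p}=\frac{2\sqrt{v_*}\,d\phi}{\sqrt{1-mv_*^2\sin^2\phi}}.$$
Hence $\theta$ and $N$ are analytic at $\rho(a)$. At that point $N>0$ and $\cos\theta=-1-2R=1+1/a$. Moreover
$$w:=e^{-\pi/h}=\mathbf q\Big(\frac{-mv_*^2}{1-mv_*^2}\Big)$$
is $1-u/\rho(a)$ times a positive analytic function.

Now $q$ and $\nu$ are negative. Separating even and odd $j$ in (6) gives
$$Q=1-a+\frac N2\Big(\Sigma(\theta,w)-2h\sum_{j\in 2\mathbb Z+1}\tilde g_\theta(jh)\Big),\qquad\tilde g_\theta(v)=\frac{v^2\coth(\theta v/2)}{\sinh\pi v}.$$
As in (8),
$$2h\sum_{j\in2\mathbb Z+1}\tilde g_\theta(jh)=\int_{\mathbb R}\tilde g_\theta-2\int_{\Gamma_{1/2}}\frac{\tilde g_\theta(v)}{w^{iv}+1}\,dv.$$
The first pole of $\coth(\theta v/2)$ above the real axis is near $2i\alpha(a)$. Moving the contour to $\Gamma_{\alpha(a)+\varepsilon}$ shows that this expression is an analytic function plus $O(|w|^{\alpha(a)+\varepsilon})$. We conclude as in the first case.

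**Case $a=-1/2$.** Put $y=(-m)^{1/4}=((1-9u)/2)^{1/4}$. Then $R=O(y^4)$, and $\kappa y^2$ is analytic in $y$ with value $1$ at $y=0$. By (5), the functions $q$, $\nu$ and $y\omega_1$ are analytic at $y=0$. There $y\omega_1>0$ and $\nu=q=\mathbf q(-1)=-e^{-\pi}$.

At $y=0$ the sum in (6) equals $\sum_j j^2q^j/(1+q^j)^2$. Its first term is less than $-|q|$, and the other terms total less than $6q^2<|q|$ in absolute value. Therefore
$$Q=\tfrac32-c\,(1-9u)^{3/4}+O(|1-9u|),\qquad c>0.$$
Corollary 5 and (D) complete the proof. ∎

## 5. Proof of Theorem 1

Regard $s$ and $t=r^2$ as independent variables, with $a=-s$ and $u=t/(1+s)^2$. Define
$$F(s,t)=\frac{Q(a,u)}{1+s}-\frac1{1-s}.$$
By (B), $F(s(t),t)=0$. For $-1<s<1/2$ we have $\gamma=\sqrt{2-2s}\in(1,2)$. For such $s$ and $0\le r<1/2$,
$$u<\rho(a)\iff r<1-\gamma/2\iff 1+s>4r-2r^2.$$
Call the curve $r=1-\gamma/2$ the *edge*. By (9), (10) and Lemma 7(a), $F$ tends to $E(\gamma)$ at the edge.

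**Step 1: the zero of $E$.** With $\theta=\theta(\gamma)$,
$$(\gamma-1)^{3/2}I(\theta)=\cot^2\frac\theta2\cdot\Big(\theta\cot\frac\theta2\Big)\cdot\frac{I(\theta)}\theta.$$
All three factors are positive and decreasing in $\theta$, the last by concavity of tanh. Since $\theta$ decreases with $\gamma$, we get $E'>0$. Also $E(1^+)=-1$ and $E(\sqrt2)>0$. So there is a unique zero $\gamma_*\in(1,\sqrt2)$. Put
$$t_*=(1-\gamma_*/2)^2=1/\mu,\qquad s_*=1-\gamma_*^2/2\in(0,\tfrac12),\qquad\alpha=\alpha_*\in(1,2).$$

**Step 2: no singularity before the edge.** Let $J_r=r(X+Y)-r^2(x\bar y+\bar xy)$. Then $(1+s)K=1+s-J_r$. For $0\le r\le1/2$, the maximum of $J_r$ on the torus is
$$\max_{0\le c\le1}(4rc-4r^2c^2+2r^2)=4r-2r^2.$$
So (1) and analytic continuation in $r$ give
$$F(s,t)=\big\langle(1+s-T_{J_r})^{-1}1,1\big\rangle-\frac1{1-s}.$$
We use this formula to extend $F$ to $4r-2r^2<1+s<2$. It shows that
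$$\partial_sF\le-(1-s)^{-2}\le-\tfrac14.\tag{12}$$

Fix $0<t<t_*$. As $s$ increases from the edge to $1$, $F$ decreases from $E(2-2r)>0$ to $-\infty$. So it has a unique root, which is analytic in $t$ by (12). Near $t=0$ this root is the series $s(t)$, by the implicit function theorem at $(0,0)$.

The root stays above the edge, and $F(s,t_*)<0$ for every $s>s_*$. Hence the root tends to $s_*$ as $t\uparrow t_*$. By Pringsheim's theorem, the series $s(t)$ converges for $|t|\le t_*$, and $s(t_*)=s_*$.

**Step 3: no other singularity on $|t|=t_*$.** By (B), $s=\Psi(t,s)$, where
$$\Psi(t,s)=(1-s)\,C\big(s,t/(1-s)^2\big)=\frac t{1-s}+\cdots$$
has nonnegative coefficients. By positivity, $C$ converges at $(s_*,t_*/(1-s_*)^2)$. Differentiating $s=\Psi(t,s)$ for $t<t_*$ and letting $t\uparrow t_*$ gives $\Psi_s(t_*,s_*)\le1$.

Let $|t_0|=t_*$ with $t_0\ne t_*$. Since $s=t+t^2+\cdots$, we have $|s(t_0)|<s_*$. Both arguments of $C$ then have strictly smaller modulus than at $t_*$, so $\Psi$ is analytic at $(t_0,s(t_0))$. Also $|\Psi_s|<1$ there. By the implicit function theorem, $s$ is analytic at $t_0$. So is $P=1/(1-s)$.

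**Step 4: expansion at $t_*$.** Put $\xi=t_*-t$. By (11), $w$ is $1-\gamma/2-r$ times a positive analytic function. So $(w,\xi)$ are analytic coordinates at $(s_*,t_*)$, with $\partial s/\partial w>0$. By (9) and Lemma 7(a), for $|\arg w|<\pi$,
$$F=-\lambda_1w+\lambda_2\xi+\lambda_3w^\alpha+O\big((|w|+|\xi|)^{\alpha+\varepsilon}\big),\qquad\lambda_3\ne0.\tag{13}$$
Here $\lambda_1>0$ by (12). Also $\lambda_2>0$, because $F=E(2-2\sqrt t)$ at $w=0$ and $E'>0$.

Let $c=\lambda_2/\lambda_1$. For small $\xi$ with $|\arg\xi|<3\pi/4$, Rouché's theorem gives a unique root $w(\xi)$ of $F$ in the disc $|w-c\xi|<c|\xi|/2$. It is simple, hence analytic in $\xi$. For $\xi>0$ it is real and positive, so it is the root found in Step 2. After decreasing $\varepsilon$, (13) gives
$$w(\xi)=c\xi+\frac{\lambda_3}{\lambda_1}(c\xi)^\alpha+O(|\xi|^{\alpha+\varepsilon}).$$
Since $1/(1-s)$ is analytic in $(w,\xi)$ with nonzero $w$-derivative,
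$$P=P(t_*)+c_1\xi+c_2\xi^\alpha+O(|\xi|^{\alpha+\varepsilon}),\qquad c_2\ne0.$$
Now (D) gives the asymptotics of $p_n$. The constant is nonzero, hence positive.

**Step 5: the deque.** We have
$$\Delta=2(1-r-\gamma/2)(1-r+\gamma/2)(1+s+2t+4r).$$
Near $t_*$ this is $w$ times a positive analytic function of $(w,\xi)$. So $\Delta(t_*)=0$ and $\Delta'(t_*^-)<0$.

As a series, $\Delta=1-10t+\sum_{n\ge2}\delta_nt^n$ with $\delta_n\ge0$. For $|t|\le t_*$ and $t\ne t_*$, it follows that
$$\Big|\frac{\Delta(t)}{t_*-t}\Big|\ge10-\sum_{n\ge2}n\delta_nt_*^{n-1}=-\Delta'(t_*^-)>0.$$
By (C), $t_*$ is therefore the only singularity of $D$ in the closed disc. Near it,
$$D=D(t_*)-c_3\sqrt\xi+O(|\xi|^{1/2+\varepsilon}),\qquad c_3>0.$$
Applying (D) gives the asymptotics of $d_n$. ∎

## 6. Proof of Theorem 2

The exponent $\pi/\theta$ varies as $t$ approaches $t_*$. We show that this produces unbounded powers of $\log\xi$, which a D-finite function cannot have.

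Let $\mathcal F$ be the ring of formal series $\sum_\beta\xi^\beta f_\beta(L)$. Here each $f_\beta$ is a polynomial, $L$ stands for $\log\xi$, and $\beta\in\frac12\mathbb N+(\alpha-1)\mathbb N$. Only finitely many such exponents lie below any given bound.

**Lemma 8.** *If a D-finite function has an asymptotic expansion $\hat f\in\mathcal F$ in a sector at $\xi=0$, then the degrees of the $f_\beta$ are bounded.*

*Proof.* Write the differential operator as $\sum_{i\ge0}\xi^i\chi_i(\xi\,d/d\xi)$, with polynomials $\chi_i$ and $\chi_0\ne0$. By Cauchy's estimates the expansion can be differentiated termwise in a smaller sector. So the operator annihilates $\hat f$. It commutes with $\partial_L$, so it annihilates every $\partial_L^k\hat f$.

The least exponent of a nonzero formal solution is a root of $\chi_0$. If the degrees were unbounded, all the $\partial_L^k\hat f$ would be nonzero and their least exponents would tend to infinity. This is impossible. ∎

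**The full expansion of $w$.** In the coordinates of Step 4, write
$$\vartheta=\pi/\theta-\alpha=\vartheta_1w+\vartheta_2\xi+\cdots.$$
On the edge, $\theta=\theta(2-2\sqrt t)$, so $\vartheta_2\ne0$. The function $w(\xi)$ is a fixed point of $\mathcal T(w)=w+F/\lambda_1$. By Lemma 7(b), for every $M$,
$$\mathcal T(w)=c\xi+A(w,\xi)+b(w,\xi)\,w^\alpha e^{\vartheta\log w}+\sum w^\beta(\log w)^d\,\Phi(w,\xi,\vartheta\log w)+O(|w|^M).\tag{14}$$
The functions $A$, $b$ and $\Phi$ are analytic, $A$ vanishes to second order, and $b(0,0)\ne0$. The pairs $(\beta,d)$ are as in Lemma 7(b).

By (13) and Cauchy's estimate, $\mathcal T'(w)=O(|\xi|^{\alpha-1})$ for $|w-c\xi|<c|\xi|/4$. So the $n$-th iterate of $\mathcal T$, started at $c\xi$, differs from $w(\xi)$ by $O(|\xi|^{\alpha+n(\alpha-1)})$. By (14), each iterate has an asymptotic expansion in $\mathcal F$. Hence $w(\xi)$ has one too, say $\hat w$. So do $P$ and $D$.

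**Its logarithms are unbounded.** Put $\lambda=1$ if $\vartheta_1c+\vartheta_2\ne0$. Otherwise put $\lambda=\alpha$, and note that then $\vartheta_1\ne0$. Give the monomial $\xi^\beta L^k$ the *weight* $\beta-\lambda k$. Weights add under multiplication.

Suppose that
$$w=c\xi+W+(\text{terms of weight}>\alpha),\tag{15}$$
where all terms of $W$ have weight $\alpha$. Then $\log w$ is $L+\log c$ plus terms of positive weight. Also $\vartheta$ is $\vartheta^\flat$ plus terms of weight greater than $\lambda$, where
$$\vartheta^\flat=\begin{cases}(\vartheta_1c+\vartheta_2)\xi,&\lambda=1,\\ \vartheta_1W,&\lambda=\alpha.\end{cases}$$
Thus $\vartheta\log w$ is $\vartheta^\flat L$, which has weight $0$, plus terms of positive weight.

In (14), $A$ and the terms with $d=0$ have weight at least $2>\alpha$. The terms with $d=1$ have weight at least $3\alpha-\lambda>\alpha$. So $\mathcal T(w)$ again has the form (15), and its part of weight $\alpha$ is $b_0\xi^\alpha\exp(\vartheta^\flat L)$, where $b_0=b(0,0)c^\alpha\ne0$.

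It follows that every iterate, and hence $\hat w$, has the form (15). For $\hat w$, write $W=\xi^\alpha f(y)$ with $y=\xi^\lambda L$. The fixed point equation gives
$$f(y)=b_0\,e^{(\vartheta_1c+\vartheta_2)y}\quad(\lambda=1),\qquad f(y)=b_0\,e^{\vartheta_1yf(y)}\quad(\lambda=\alpha).$$
The exponential of a nonconstant polynomial is never a polynomial. So in both cases $f$ is not a polynomial, and $W$ contains unbounded powers of $L$.

**Conclusion.** The series $P$ is an analytic function of $(w,\xi)$ with nonzero $w$-derivative. So the weight $\alpha$ part of its expansion is a nonzero multiple of $W$.

By (C) and Step 5, $D=D_0(w,\xi)+D_1(w,\xi)\sqrt w$, with $D_0,D_1$ analytic and $D_1(0,0)\ne0$. So the weight $\alpha-\frac12$ part of its expansion is a nonzero multiple of $\xi^{-1/2}W$, plus possibly a multiple of $\xi$.

Both expansions contain unbounded powers of $L$. By Lemma 8, neither $P$ nor $D$ is D-finite. ∎
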